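\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,enumitem,geometry}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
\newcommand{\sk}{\texttt{SK}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\sign}{sign}

\title{Gap-Free Matrix Scaling from Matrix-Vector Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Sinkhorn-Knopp (\sk) algorithm accesses an $m\times n$ matrix only through matrix-vector products. To reach accuracy $\varepsilon$, {\sk} and its accelerated variants use a number of products that is polynomial in $1/\varepsilon$ or in the inverse of a spectral gap. We remove both dependences. Our randomized algorithm uses $\tO(D)$ products and $\tO(D(m+n))$ further arithmetic operations, where $D$ is the $\ell_\infty$-norm of the logarithmic scaling. For positive matrices with polynomially bounded data, this is a polylogarithmic number of products. The main tool is a solver for graph Laplacian systems that multiplies by the graph polylogarithmically many times and otherwise runs in time nearly linear in the number of vertices. We also determine the deterministic complexity of the problem: it is $\tilde\Theta(\sqrt{D/\varepsilon})$ products when $D\lesssim 1/\varepsilon$ and the dimension is large. Randomization therefore gives an exponential speedup for matrix scaling.
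\end{abstract}

\section{Introduction}

An instance $(A,p,q)$ of matrix scaling consists of a matrix $A\in\R^{m\times n}_+$ and positive vectors $p\in\R^m$, $q\in\R^n$. The task is to multiply the rows and columns of $A$ by positive numbers so that the row sums become $p$ and the column sums become $q$. The problem is the computational core of entropic optimal transport \cite{cuturi} and has many other uses \cite{idel}.

The standard method is Sinkhorn-Knopp (\sk) \cite{sinkhorn}, which normalizes rows and columns in turn. An iteration multiplies one vector by $A$ and one by $A^\top$, and does $\Ocal(m+n)$ other work. In particular, $A$ is never formed. This matters in large applications, where $A$ is a dense convolution, a heat kernel or a factored matrix that can be applied in nearly linear time \cite{solomon}.

The price is slow convergence. Let $D$ be the $\ell_\infty$-norm of the logarithmic scaling, and let $\sigma_2$ be the spectral gap of the scaled matrix. {\sk} reaches accuracy $\varepsilon$ in $\Ocal(D/\varepsilon)$ iterations \cite{dgk}, and its asymptotic contraction factor is $1-\sigma_2$ \cite{knight}. Gao, Qu, Ye and Udell \cite{gao} made this local rate nonasymptotic. They also accelerated both bounds, to $\sqrt{D/\varepsilon}$ times a power of the dimension and, locally, to $\sigma_2^{-1/2}\log(1/\varepsilon)$. Second-order methods need only $\tO(D)$ iterations whatever the gap \cite{alow,cmtv}, but they work with the individual entries of $A$. We ask how many products matrix scaling requires, and whether the second-order rate can be attained at essentially the cost per iteration of {\sk}.

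\paragraph{Contributions.}
\begin{itemize}[leftmargin=10pt]
\item We give a randomized algorithm that scales $A$ with $\tO(D)$ products and $\tO(D(m+n))$ other operations (Theorem~\ref{thm:main}). The bound does not involve $\sigma_2$ and is polylogarithmic in $1/\varepsilon$.
\item We reduce solving a Laplacian system to multiplying by the Laplacian. For every weighted graph on $N$ vertices, polylogarithmically many products and $\tO(N)$ other operations suffice (Theorem~\ref{thm:learn} and Corollary~\ref{coro:solve}).
\item We give a deterministic algorithm that uses $\Ocal((D+\sqrt{D/\varepsilon})\log(D/\varepsilon))$ products in every dimension. We prove that every deterministic algorithm needs $\Omega(\sqrt{D/\varepsilon})$ products when $D\lesssim1/\varepsilon$ (Theorems~\ref{thm:acc} and~\ref{thm:lower}). On $n\times n$ instances with $D\le4$, deterministic algorithms can need $\Omega(n^{1/4})$ products where the randomized algorithm needs $\log^{\Ocal(1)}n$.
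\end{itemize}

\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
Method & Access to $A$ & Cost\\
\midrule
{\sk} \cite{dgk} & products & $\Ocal(D/\varepsilon)$ products\\
{\sk}, uniform margins \cite{he} & products & $\Ocal((D+\log(n/\varepsilon))/\sigma_2)$ products\\
Global acceleration \cite{gao} & products & $\Ocal(\sqrt{nD/\varepsilon})$ products\\
Local acceleration \cite{gao} & products & $\Ocal(\sigma_2^{-1/2}\log(1/\varepsilon))$ products\\
Second-order methods \cite{alow,cmtv} & entries & $\tO(D\nnz(A))$ operations\\
\midrule
Theorems~\ref{thm:acc}, \ref{thm:lower} (deterministic) & products & $\tilde\Theta(\sqrt{D/\varepsilon})$ products, for $D\lesssim1/\varepsilon$\\
Theorem~\ref{thm:main} (randomized) & products & $\tO(D)$ products\\
\bottomrule
\end{tabular}
\caption{Bounds for $m=n$, probability margins and $\ell_1$-error $\varepsilon$. Each product-based method does $\tO(n)$ other work per product. The global bound of \cite{gao} has been converted from $\ell_2$-error.}
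\end{table}

\subsection{Related literature}

\paragraph{Sinkhorn-Knopp and its acceleration.} Following \cite{gao}, He \cite{he} showed that $\sigma_2$ controls the entire trajectory of {\sk} for doubly stochastic scaling, and that {\sk} can need $\Omega(D)$ iterations even when $\sigma_2$ is constant. Wang \cite{wang} studies the sharp sublinear rate. Other accelerated first-order methods appear in \cite{alow,chenxu}. Our deterministic method is Nesterov's scheme \cite{nesterov} with a separate step on rows that carry too much mass, in the spirit of gradient truncation for packing programs \cite{ao}.

\paragraph{Second-order matrix scaling.} Box-constrained Newton methods for matrix scaling are due to \cite{alow,cmtv}, and our outer iteration is theirs. For an explicitly given matrix, convex flow algorithms run in time $\nnz(A)^{1+o(1)}$ under quasipolynomial bounds on the data and the accuracy \cite{flow}. We do not improve these bounds for explicit input. They are at least $mn$ for a dense matrix, however cheaply it can be applied, and this is the cost that we remove.

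\paragraph{Laplacian systems and matrix-vector queries.} Laplacian systems can be solved in time nearly linear in the number of \emph{edges} \cite{st,ks}. Multiplication, sparsification and solving for specific kernel graphs are studied in \cite{acss}, and connectivity can be decided with polylogarithmically many products \cite{auza}. The closest work is that of Jambulapati, Li, Musco, Shiragur, Sidford and Tian \cite{jlmsst}. They recover an approximation of a Laplacian from polylogarithmically many products by solving a semidefinite program over all pairs of vertices, in $\tO(N^2)$ time. Combining their method with \cite{cmtv} would give our product count, but each iteration would cost as much as writing down a dense matrix. Theorem~\ref{thm:learn} brings this cost down to $\tO(N)$. For general positive definite systems, even randomized algorithms need polynomially many products \cite{bhsw}.

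\section{Matrix scaling with matrix-vector products}

\paragraph{Notation.} We write $\|\cdot\|$ for the Euclidean norm, $\|x\|_M^2=x^\top Mx$, and $\langle M,M'\rangle=\tr(M^\top M')$. The sum of the absolute entries of a matrix is $\|\cdot\|_1$. The diagonal matrix with diagonal $d$ is $\Dcal(d)$, and $P=\Dcal(p)$, $Q=\Dcal(q)$. Scalar functions act on vectors entrywise. A \emph{graph} is a symmetric nonnegative matrix $W$ with zero diagonal. Its Laplacian $L_W=\Dcal(W\1)-W$ satisfies $\|x\|_{L_W}^2=\sum_{i<j}W_{ij}(x_i-x_j)^2$. For a scaling instance we set $N=m+n$. The accuracy $\varepsilon$ and the failure probability $\delta$ lie in $(0,\frac12]$, and $\tO$ hides powers of $\log(ND/(\varepsilon\delta))$.

\subsection{The problem and the model}

A \emph{product} is an evaluation of $Ax$ or $A^\top y$ at a real vector chosen by the algorithm. Products are the only access to $A$. All other work is counted in exact real arithmetic, with unit cost for field operations, comparisons, elementary functions and uniform random numbers. We assume the following throughout.

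\begin{enumerate}[leftmargin=25pt,label=\textbf{A\arabic*:},ref=\textbf{A\arabic*}]
\item\label{A1} $\|A\|_1=\|p\|_1=\|q\|_1=1$, and for some $z^\star=(u^\star,v^\star)$ the matrix $A^\star=\Dcal(\e^{u^\star})A\Dcal(\e^{-v^\star})$ has margins $p$ and $q$.
\end{enumerate}
We choose $z^\star$ of least $\ell_\infty$-norm and set
\[
D=\max\{1,\|z^\star\|_\infty\},\qquad \sigma_2=\lambda_2\big(I-P^{-1/2}A^\star Q^{-1}(A^\star)^\top P^{-1/2}\big),
\]
where $\lambda_2$ is the second smallest eigenvalue. Normalizing $A$ takes one product. It at most doubles $D$, because $\|A^\star\|_1=1$ forces $|\log\|A\|_1|\le2\|z^\star\|_\infty$. We do not assume $\sigma_2>0$.

\paragraph{Dual potential.} The point $z^\star$ minimizes the convex function
\[
\varphi(z)=\textstyle\sum_{i,j}a_{ij}\e^{u_i-v_j}-\langle p,u\rangle+\langle q,v\rangle,\qquad z=(u,v).
\]
The total $\ell_1$-error in the margins of $A(z)=\Dcal(\e^u)A\Dcal(\e^{-v})$ equals $\|\nabla\varphi(z)\|_1$. We call $z$ an \emph{$\varepsilon$-approximate scaling} if this error is at most $\varepsilon$. The Hessian is a Laplacian:
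\begin{equation}\label{eq:hess}
\nabla^2\varphi(z)=L_W,\qquad W=\begin{pmatrix}0&A(z)\\A(z)^\top&0\end{pmatrix}.
\end{equation}
A product with $W$ costs one product with $A$ and one with $A^\top$.

\section{Gap-free convergence with randomization}\label{sec:rand}

We first show how to solve linear systems in the Hessian \eqref{eq:hess}, and then use these solves to minimize $\varphi$. All proofs are in the appendix.

\subsection{Learning a Laplacian from products}

Let $W$ be any graph on $N\ge2$ vertices, let $L=L_W$, and fix $\mu>0$. Let $\ell$ be the least even integer with
\[
\ell\ge c_0\log\big(N(2+\|W\|_1/\mu)/\delta\big),
\]
where $c_0$ is a sufficiently large absolute constant. Set
\[
T=500^4\ell^5,\qquad \chi=4\ell T,\qquad \kappa=10^7\ell^2\chi .
\]

We approximate $L$ without trying to locate its edges. Given disjoint sets of vertices $S$, called clusters, and positive weights $d_i$ on their elements, define the \emph{cluster Laplacian} $C$ by
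\begin{equation}\label{eq:cluster}
\|x\|_C^2=\sum_S\min_{c\in\R}\sum_{i\in S}d_i(x_i-c)^2=\sum_S\sum_{\{i,j\}\subseteq S}\frac{d_id_j}{d(S)}(x_i-x_j)^2,
\end{equation}
where $d(S)=\sum_{i\in S}d_i$. The second expression shows that $C$ is a graph Laplacian. The first represents it by one star per cluster, so sparse solvers apply to sums of such matrices (Lemma~\ref{lem:stars}).

\paragraph{Clustering by random walks.} Algorithm~\ref{alg:cluster} groups vertices from which the random walk has similar distributions. It compares the distributions through Cauchy projections \cite{indyk}, which can be computed by products, and converts each projection to a bit as in \cite{raginsky}.

\begin{algorithm}[h]
\textbf{input} products with a graph $W$\\
Compute $d=W\1$ and discard the vertices with $d_i=0$\\
Write $G=\Dcal(d)^{-1}W$ and $\bar G=\frac1T\sum_{t=0}^{T-1}G^t$\\
\For{$a=1,\dots,\ell$}{
Draw $\xi$ with independent standard Cauchy entries, and $\theta$ uniformly from $[0,2\pi)$\\
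Append the bit $\sign\sin((\bar G\xi)_i+\theta)$ to the label of each vertex $i$
}
Group the vertices by label and return the cluster Laplacian $C$ with weights $d$
\caption{Clustering from products\label{alg:cluster}}
\end{algorithm}

\begin{lem}\label{lem:cluster}
On any graph $W$ with $N$ vertices, Algorithm~\ref{alg:cluster} uses $\Ocal(\ell T)$ products and $\Ocal(\ell TN)$ other operations. Moreover,
\begin{enumerate}[leftmargin=15pt]
\item $C\preceq4TL_W$ with probability at least $1-N^2(4/5)^\ell$;
\item the expected weight of the edges between different clusters is at most $1/500$ of the total edge weight.
\end{enumerate}
\end{lem}

The first property holds because two vertices whose walks overlap can be joined through the overlap. The second holds because the entropy of a walk cannot grow by more than $\log N$, so the endpoints of a typical edge have similar walks. This entropy inequality is familiar from the study of harmonic functions \cite{bdky}. Replacing well-connected pieces by complete graphs is also a known sparsification device \cite{cglnps}.

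\paragraph{Capturing one direction.} The few edges between clusters may carry all of the energy $\|y\|_L^2$ of a given vector $y\ne0$. We therefore reweight the graph toward the edges that $y$ stretches. For the $\ell$ scales $s=2^{1-j}\|y\|$, $0\le j<\ell$, define
\[
W^s_{ij}=W_{ij}\sin^4\big((y_i-y_j)/s\big).
\]
Since $\sin^4t=(3-4\cos2t+\cos4t)/8$ and $\cos(a-b)=\cos a\cos b+\sin a\sin b$, a product with $W^s$ costs five products with $W$. Let $C_s$ be the output of Algorithm~\ref{alg:cluster} on $W^s$. Put $C(y)=\sum_sC_s$, and $C(0)=0$.

\begin{lem}\label{lem:capture}
For every fixed $y$,
\begin{enumerate}[leftmargin=15pt]
\item $C(y)\preceq\chi L$ with probability at least $1-\ell N^2(4/5)^\ell$;
\item if $\|y\|_L^2\ge4^{1-\ell}\|W\|_1\|y\|^2$, then $\|y\|_{C(y)}^2\ge\|y\|_L^2/160$ with probability at least $1/2$.
\end{enumerate}
\end{lem}

\paragraph{Capturing all directions.} Algorithm~\ref{alg:learn} maintains an approximation $H$. It draws a random vector from the directions in which $H$ underestimates $L$ the most, and adds the matrix that captures this vector. The loop resembles the cut-matching game \cite{krv}. We measure progress by a trace power, as in \cite{leesun}:
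\[
\Psi(H)=\tr\big((H^{-1}L)^\ell\big).
\]

\begin{algorithm}[h]
\textbf{input} products with a graph $W$, and $\mu>0$\\
$H=\mu I$\\
\For{$\bar\lambda=2^\ell,2^{\ell-1},\dots,2$}{
\For{$t=1,\dots,\kappa$}{
Draw $\xi\sim\mathcal N(0,H)$ and compute $\tilde y\approx(H^{-1}L)^{\ell/2}H^{-1}\xi$\\
$H\leftarrow H+C(\tilde y)/(\chi\bar\lambda)$
}}
\caption{Learning a Laplacian\label{alg:learn}}
\end{algorithm}

We say that $x$ solves $Mx=b$ \emph{to accuracy $\vartheta$} if $\|x-M^{-1}b\|_M\le\vartheta\|M^{-1}b\|_M$. In Algorithm~\ref{alg:learn}, each application of $H^{-1}$ uses Lemma~\ref{lem:stars} with accuracy $1/(2000\ell\sqrt{N\chi})$ and failure probability $2^{-\ell}$. A step is \emph{faulty} if one of its solves fails or if $C(\tilde y)\not\preceq\chi L$.

\begin{lem}\label{lem:progress}
Suppose $\bar\lambda/2<\lambda_{\max}(H^{-1}L)\le\bar\lambda$ at the start of a step. With probability at least $1/40$, the step is not faulty and its result $H^+$ satisfies
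\[
\Psi(H^+)\le\Big(1-\frac1{8000\ell\chi}\Big)\Psi(H).
\]
\end{lem}

For a general matrix, fitting one vector repairs only one direction. Here $C(\tilde y)$ is a nonnegative combination of fewer than $N^2$ fixed rank-one matrices, and a Gaussian vector overestimates none of them by more than a logarithmic factor. Fitting the sample therefore fits its whole covariance.

\begin{thm}\label{thm:learn}
Algorithm~\ref{alg:learn} uses $\Ocal(\ell^{16})$ products with $W$ and $N\ell^{\Ocal(1)}$ other operations. Its output $H$ is $\mu I$ plus a sum of $\Ocal(\ell^{10})$ cluster Laplacians. With probability at least $1-\delta$,
\[
L\preceq H\preceq\mu I+\kappa L,\qquad \kappa=\Ocal(\ell^8).
\]
\end{thm}

\begin{coro}\label{coro:solve}
Let $\Lambda\succeq\mu I$ be diagonal and let $\vartheta\in(0,\frac12]$. With probability at least $1-\delta$, the system $(L+\Lambda)x=b$ can be solved to accuracy $\vartheta$ using $(\ell+\log\frac1\vartheta)^{\Ocal(1)}$ products with $W$ and $N(\ell+\log\frac1\vartheta)^{\Ocal(1)}$ other operations.
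\end{coro}

\subsection{Algorithm analysis}

The quadratic model of $\varphi$ is accurate on an $\ell_\infty$-ball of constant radius, so we need to minimize it approximately over a box. The routine of \cite{cmtv} for this task eliminates vertices of an explicit graph. We use one that needs only linear solves.

Let $M=L+\Lambda$ with $\Lambda\succeq\mu I$ diagonal, let $g\ne0$, and let $J\ge1$ be an integer. The routine $\texttt{Box}(M,g,J)$ starts from $w^0=|g|$ and does the following for $j=0,\dots,J$:
\begin{enumerate}[leftmargin=15pt]
\item Compute $\tilde d^j$, which approximates $d^j=-(M+\Dcal(w^j))^{-1}g$ to accuracy $\min\{\frac14,\frac{\mu}{2\|g\|}\}$.
\item Obtain $w^{j+1}$ from $w^j$ by halving the coordinates $i$ with $|\tilde d^j_i|\le\frac32$.
\end{enumerate}
It returns $\tilde d^J$.

\begin{lem}\label{lem:box}
Let $d$ be the output of $\texttt{Box}(M,g,J)$, and let $E=-\langle g,d^J\rangle\ge0$. Then $\|d\|_\infty\le4J$, $\langle g,d\rangle\le-\frac34E$, $\|d\|_M^2\le2E$, and
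\[
E\ge\max_{\|h\|_\infty\le1}\big\{-\langle g,h\rangle-\tfrac12\|h\|_M^2\big\}-2^{-J-1}\|g\|_1 .
\]
\end{lem}

Given a guess $R\ge1$ for $D$, let $\gamma=\varepsilon^2/50$ and $J=\lceil c_1\log(NR/\varepsilon)\rceil$, where $c_1$ is a sufficiently large absolute constant. To keep the iterates bounded, we minimize
\[
F(z)=\varphi(z)+\frac\gamma N\sum_{i=1}^N\big(\cosh(z_i/R)-1\big).
\]
Its Hessian is the Laplacian \eqref{eq:hess} plus a diagonal matrix that dominates $\mu I$ for $\mu=\gamma/(NR^2)$.

\begin{algorithm}[h]
\textbf{input} products with $A$ and $A^\top$, margins $p,q$, accuracy $\varepsilon$, guess $R$\\
$z=0$\\
\For{$t=1,\dots,\lceil96RJ^3\rceil$}{
Stop if $\nabla F(z)=0$\\
$d=\texttt{Box}(\nabla^2F(z),\nabla F(z),J)$, with all systems solved by Corollary~\ref{coro:solve}\\
$z\leftarrow z+d/(8J)$
}
\caption{Gap-free matrix scaling\label{alg:main}}
\end{algorithm}

\begin{thm}\label{thm:main}
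Under \ref{A1}, Algorithm~\ref{alg:main} with the guesses $R=1,2,4,\dots$ finds an $\varepsilon$-approximate scaling, with probability at least $1-\delta$, using
\[
D\log^{\Ocal(1)}\Big(\frac{ND}{\varepsilon\delta}\Big)\ \text{products}\qquad\text{and}\qquad ND\log^{\Ocal(1)}\Big(\frac{ND}{\varepsilon\delta}\Big)\ \text{other operations.}
\]
\end{thm}

\subsection{Implications and extensions}

\paragraph{Positive matrices.} For positive input, $D$ is logarithmic in the data.

\begin{coro}\label{coro:pos}
Let $A>0$. Let $\omega$ be the ratio of its largest entry to its smallest, and let $s$ be the smallest entry of $(p,q)$. Then $D\le\max\{1,\log(\omega/s)\}$. Hence $\log^{\Ocal(1)}(N\omega/(s\varepsilon\delta))$ products suffice to find an $\varepsilon$-approximate scaling with probability at least $1-\delta$.
\end{coro}

\paragraph{Entropic optimal transport.} For costs $c_{ij}\in[0,1]$ and regularization $\eta$, the kernel $a_{ij}\propto\e^{-c_{ij}/\eta}$ has $\log\omega\le1/\eta$. If a product takes $T_A$ operations, the total cost is $\tO((T_A+N)(1+1/\eta+\log(1/s)))$. For example, every translation-invariant cost on a regular grid of fixed dimension has $T_A=\Ocal(N\log N)$ by the fast Fourier transform. No smoothness or convexity of the cost is needed.

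\paragraph{Implicit graphs.} Theorem~\ref{thm:learn} is not specific to scaling. If $W$ is connected and $\mu\le\lambda_2(L)/2$, then $H-\mu I$ is a graph Laplacian with a description of nearly linear size, and $\frac12L\preceq H-\mu I\preceq\kappa L$. Any family of graphs with fast exact multiplication thus has a fast construction of preconditioners.

\section{Optimal deterministic acceleration}\label{sec:det}

{\sk} and the product-based accelerations of \cite{gao} are deterministic. This section determines how far such methods can go.

\subsection{Dimension-free acceleration}

As in \cite{gao}, we eliminate $v$ by normalizing the columns. Up to a constant, this leaves the semi-dual function
\[
\zeta(u)=\textstyle\sum_jq_j\log(A^\top\e^u)_j-\langle p,u\rangle .
\]
Its gradient is $r(u)-p$, where $r(u)$ is the vector of row sums after column normalization. It costs two products. Given $R\ge D$, set
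\[
\tau=\tfrac1{50}\min\{1/R,\sqrt{\varepsilon/R}\},\qquad\lambda=10\tau^2,\qquad f(u)=\zeta(u)+\tfrac\lambda2\|u\|_P^2 .
\]
The curvature of $\zeta$ in coordinate $i$ is controlled by $r_i$, which may be far larger than $p_i$. In that case the gradient in coordinate $i$ is large as well, and a fixed downward step gains more than the accelerated analysis requires.

\begin{algorithm}[h]
\textbf{input} products with $A$ and $A^\top$, margins $p,q$, accuracy $\varepsilon$, bound $R$\\
$u=w=0$\\
\For{$t=1,2,\dots$}{
$y=(u+\tau w)/(1+\tau)$ and $\bar w=(1-\tau)w+\tau y$\\
$w\leftarrow\bar w-\frac\tau\lambda P^{-1}\nabla f(y)$, with each coordinate clipped to $[-2R,2R]$\\
$u_i\leftarrow y_i+\tau(w_i-\bar w_i)$ if $r_i(y)\le4p_i$, and $u_i\leftarrow y_i-\frac15$ otherwise
}
\caption{Dimension-free accelerated scaling\label{alg:acc}}
\end{algorithm}

\begin{thm}\label{thm:acc}
Under \ref{A1} and with $R\ge D$, Algorithm~\ref{alg:acc} satisfies $\|\nabla\zeta(u)\|_1\le\varepsilon$ after
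\[
\big\lceil50\max\{R,\sqrt{R/\varepsilon}\}\log(128R/\varepsilon^2)\big\rceil
\]
iterations. Each iteration takes two products and $\Ocal(N)$ other operations. A final column normalization gives an $\varepsilon$-approximate scaling.
\end{thm}

\subsection{A matching lower bound}

The lower bound places no restriction on the query vectors or on the computation between products.

\begin{thm}\label{thm:lower}
Let $R\ge4$, $0<\varepsilon\le1/(128R)$ and $k=\lfloor\sqrt{R/(128\varepsilon)}\rfloor$. Let $n\ge R/\varepsilon^2$ be a multiple of $k$. There are margins $p,q\in\R^n$ with the following property. Every deterministic algorithm that makes at most $k/2-3$ products fails to return an $\varepsilon$-approximate scaling for some $n\times n$ matrix that satisfies \ref{A1} with
\[
D\le R,\qquad\sigma_2\ge\e^{-2R}/(2k^2).
\]
\end{thm}

The proof uses a resisting oracle \cite{ny} that hides a path of $k$ blocks. The usual way to hide such a path is a rotation, which would destroy nonnegativity. We instead assign the coordinates to blocks fractionally. By choosing vertices of a polytope, as in discrepancy theory \cite{bf}, we keep all but $k^2$ of the assignments integral.

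\begin{rem}
Take $R=4$, $\varepsilon=1/(32k^2)$ and $n=4096k^4$. The lower bound is then simultaneously $\Omega(\varepsilon^{-1/2})$, $\Omega(\sigma_2^{-1/2})$ and $\Omega(n^{1/4})$. So neither square root in the accelerated rates can be improved by a deterministic bound that is polylogarithmic in the other parameters. Theorem~\ref{thm:main} solves the same instances with $\log^{\Ocal(1)}n$ products.
\end{rem}

\section{Conclusion}

With access to $A$ only through products, deterministic matrix scaling costs $\tilde\Theta(\sqrt{D/\varepsilon})$ products when $D\lesssim1/\varepsilon$ and the dimension is large. Randomized scaling costs $\tO(D)$ products, with nearly linear work per product. The randomized result is theoretical: its logarithmic exponents and constants are large, we have not analyzed rounding errors, and we report no experiments. We also do not prove that linear dependence on $D$ is necessary for randomized algorithms.

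\begin{thebibliography}{99}
\small
\bibitem{alow} Z.~Allen-Zhu, Y.~Li, R.~Oliveira, and A.~Wigderson. Much faster algorithms for matrix scaling. \emph{FOCS}, 2017.
\bibitem{ao} Z.~Allen-Zhu and L.~Orecchia. Nearly linear-time packing and covering LP solvers. \emph{Math. Program.}, 175, 2019.
\bibitem{acss} J.~Alman, T.~Chu, A.~Schild, and Z.~Song. Algorithms and hardness for linear algebra on geometric graphs. \emph{FOCS}, 2020.
\bibitem{auza} A.~Auza and T.~Lee. On the query complexity of connectivity with global queries. arXiv preprint, 2021.
\bibitem{bf} J.~Beck and T.~Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.}, 3, 1981.
\bibitem{bdky} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.}, 43, 2015.
\bibitem{bhsw} M.~Braverman, E.~Hazan, M.~Simchowitz, and B.~Woodworth. The gradient complexity of linear regression. \emph{COLT}, 2020.
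\bibitem{flow} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{FOCS}, 2022.
\bibitem{chenxu} L.~Chen and Z.~Xu. Accelerating Sinkhorn for entropy-regularized optimal transport. arXiv:2605.30267, 2026.
\bibitem{cglnps} J.~Chuzhoy, Y.~Gao, J.~Li, D.~Nanongkai, R.~Peng, and T.~Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. \emph{FOCS}, 2020.
\bibitem{cmtv} M.~B. Cohen, A.~M\k{a}dry, D.~Tsipras, and A.~Vladu. Matrix scaling and balancing via box constrained Newton's method and interior point methods. \emph{FOCS}, 2017.
\bibitem{cuturi} M.~Cuturi. Sinkhorn distances: Lightspeed computation of optimal transport. \emph{NeurIPS}, 2013.
\bibitem{dgk} P.~Dvurechensky, A.~Gasnikov, and A.~Kroshnin. Computational optimal transport: Complexity by accelerated gradient descent is better than by Sinkhorn's algorithm. \emph{ICML}, 2018.
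\bibitem{gao} W.~Gao, Z.~Qu, Y.~Ye, and M.~Udell. Tight nonasymptotic local convergence of Sinkhorn-Knopp. arXiv:2608.11760, 2026.
\bibitem{he} K.~He. Global Sinkhorn convergence and spectral stability of matrix scaling. arXiv:2611.08963, 2026.
\bibitem{idel} M.~Idel. A review of matrix scaling and Sinkhorn's normal form for matrices and positive maps. arXiv:1609.06349, 2016.
\bibitem{indyk} P.~Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. \emph{J. ACM}, 53, 2006.
\bibitem{jlmsst} A.~Jambulapati, J.~Li, C.~Musco, K.~Shiragur, A.~Sidford, and K.~Tian. Structured semidefinite programming for recovering structured preconditioners. \emph{NeurIPS}, 2023.
\bibitem{krv} R.~Khandekar, S.~Rao, and U.~Vazirani. Graph partitioning using single commodity flows. \emph{J. ACM}, 56, 2009.
\bibitem{knight} P.~A. Knight. The Sinkhorn--Knopp algorithm: Convergence and applications. \emph{SIAM J. Matrix Anal. Appl.}, 30, 2008.
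\bibitem{ks} R.~Kyng and S.~Sachdeva. Approximate Gaussian elimination for Laplacians: Fast, sparse, and simple. \emph{FOCS}, 2016.
\bibitem{leesun} Y.~T. Lee and H.~Sun. Constructing linear-sized spectral sparsification in almost-linear time. \emph{FOCS}, 2015.
\bibitem{menon} M.~V. Menon. Matrix links, an extremization problem, and the reduction of a non-negative matrix to one with prescribed row and column sums. \emph{Canad. J. Math.}, 20, 1968.
\bibitem{ny} A.~Nemirovski and D.~Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{nesterov} Y.~Nesterov. \emph{Introductory Lectures on Convex Optimization}. Kluwer, 2004.
\bibitem{raginsky} M.~Raginsky and S.~Lazebnik. Locality-sensitive binary codes from shift-invariant kernels. \emph{NeurIPS}, 2009.
\bibitem{sinkhorn} R.~Sinkhorn and P.~Knopp. Concerning nonnegative matrices and doubly stochastic matrices. \emph{Pacific J. Math.}, 21, 1967.
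\bibitem{solomon} J.~Solomon, F.~de Goes, G.~Peyr\'e, M.~Cuturi, A.~Butscher, A.~Nguyen, T.~Du, and L.~Guibas. Convolutional Wasserstein distances: Efficient optimal transportation on geometric domains. \emph{ACM Trans. Graph.}, 34, 2015.
\bibitem{st} D.~A. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. \emph{SIAM J. Matrix Anal. Appl.}, 35, 2014.
\bibitem{wang} G.~Wang. Sharp $O(1/k)$ convergence rate for the Sinkhorn algorithm via a local analysis. arXiv:2606.28973, 2026.
\end{thebibliography}

\newpage
\appendix
\part*{Appendix}

\section{Proofs of results in Section~\ref{sec:rand}}

\subsection{Auxiliary results}

The function $(\e^t-1-t)/t^2$ is increasing, so
\begin{equation}\label{eq:exp}
t^2/3\le\e^t-1-t\le t^2\qquad\text{for }|t|\le1 .
\end{equation}

\begin{lem}[\cite{st,ks}]\label{lem:sdd}
Let $M$ be an explicitly given symmetric, diagonally dominant, positive definite matrix with $e\ge2$ nonzero entries. With probability at least $1-\delta$, a system $Mx=b$ can be solved to accuracy $\vartheta\le\frac12$ in $e\log^{\Ocal(1)}(e/\delta)\log(1/\vartheta)$ operations.
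\end{lem}

The failure probability of the cited solvers is reduced to $\delta$ by repeating them and keeping the output with the least value of $\frac12\|x\|_M^2-\langle b,x\rangle$.

\begin{lem}\label{lem:stars}
Let $H$ be the sum of a positive diagonal matrix $\Lambda$ and at most $t$ cluster Laplacians, where $t\ge1$. A sample from $\mathcal N(0,H)$ costs $\Ocal(tN)$ operations. With probability at least $1-\delta$, a system in $H$ can be solved to accuracy $\vartheta$ in $tN\log^{\Ocal(1)}(tN/\delta)\log(1/\vartheta)$ operations.
\end{lem}

\begin{proof}
Each cluster Laplacian is $K_a^\top K_a$, where $(K_ax)_i=\sqrt{d_i}(x_i-\bar x_S)$ and $\bar x_S$ is the weighted mean over the cluster of $i$. Both $K_a$ and $K_a^\top$ can be applied in $\Ocal(N)$ operations. For independent standard Gaussian vectors $g_a$, the vector $\Lambda^{1/2}g_0+\sum_aK_a^\top g_a$ has covariance $H$.

Next, treat each number $c$ in \eqref{eq:cluster} as a new variable. This gives a diagonally dominant positive definite matrix $\hat H$ with $\Ocal(tN)$ nonzero entries and $\|x\|_H=\min_c\|(x,c)\|_{\hat H}$. The solution $(x,c)$ of $\hat H(x,c)=(b,0)$ satisfies $Hx=b$ and $\|(x,c)\|_{\hat H}=\|x\|_H$. Apply Lemma~\ref{lem:sdd} to $\hat H$ and discard the new variables, which does not increase the error.
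\end{proof}

\subsection{Proof of Lemma~\ref{lem:cluster}}

Each vector $\bar G\xi$ takes $T-1$ products, and the labels can be grouped by radix sort. This gives the cost. We may assume $W\ne0$. Write $G^t_i$ and $\bar G_i$ for the $i$-th rows of $G^t$ and $\bar G$, which are probability vectors. Let $\rho_{ij}=\|\bar G_i-\bar G_j\|_1$.

\paragraph{One bit.} The difference $X=(\bar G\xi)_i-(\bar G\xi)_j$ is Cauchy with scale $\rho_{ij}$, so $\E\cos X=\e^{-\rho_{ij}}$. Let $\alpha\in[0,\pi]$ be the distance from $X$ to $2\pi\mathbb Z$. Given $\xi$, the bits of $i$ and $j$ differ with probability $\alpha/\pi$. We have
\[
\frac{1-\cos X}\pi\le\frac\alpha\pi\le\sin\frac\alpha2=\sqrt{\frac{1-\cos X}2}.
\]
Taking expectations, with Jensen's inequality on the right, gives
\begin{equation}\label{eq:bit}
(1-\e^{-\rho_{ij}})/\pi\le\Pr[\text{the bits of $i$ and $j$ differ}]\le\sqrt{\rho_{ij}/2}.
\end{equation}

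\paragraph{Proof of property 1.} If $\rho_{ij}>1$, the left side of \eqref{eq:bit} exceeds $1/5$. So with probability at least $1-N^2(4/5)^\ell$, every pair in a common cluster has $\rho_{ij}\le1$. Assume this event, fix $x$, and put $e_i=\sum_c\bar G_{ic}(x_i-x_c)^2$. For $i,j$ in a common cluster, $\sum_c\min\{\bar G_{ic},\bar G_{jc}\}=1-\rho_{ij}/2\ge\frac12$. Therefore
\[
\tfrac12(x_i-x_j)^2\le\sum_c\min\{\bar G_{ic},\bar G_{jc}\}\big[2(x_i-x_c)^2+2(x_j-x_c)^2\big]\le2(e_i+e_j).
\]
The second expression in \eqref{eq:cluster} now gives $\|x\|_C^2\le4\sum_id_ie_i$.

The matrix $G$ is self-adjoint in the inner product weighted by $d$, and its spectrum lies in $[-1,1]$. On this interval $1-\lambda^t\le t(1-\lambda)$. Hence
\[
\textstyle\sum_id_ie_i=2x^\top\Dcal(d)(I-\bar G)x\le(T-1)\,x^\top\Dcal(d)(I-G)x\le T\|x\|_{L_W}^2 .
\]

\paragraph{Proof of property 2.} Let $\pi_i=d_i/\|W\|_1$. Let $\E_{ij}$ denote the average over pairs drawn with probability $\pi_iG_{ij}=W_{ij}/\|W\|_1$. Let $h_t=\sum_i\pi_i\operatorname{Ent}(G^t_i)\in[0,\log N]$, where $\operatorname{Ent}$ is the Shannon entropy. Since $G^{t+1}_i=\sum_jG_{ij}G^t_j$ and $\pi$ is stationary,
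\[
\E_{ij}\operatorname{KL}(G^t_j\,\|\,G^{t+1}_i)=h_{t+1}-h_t .
\]
By Pinsker's inequality and Cauchy-Schwarz,
\[
\frac1T\sum_{t=0}^{T-1}\E_{ij}\|G^t_j-G^{t+1}_i\|_1\le\sqrt{\frac{2\log N}T}.
\]
The average of $G^{t+1}_i$ over $0\le t<T$ is within $2/T$ of $\bar G_i$ in $\ell_1$. It follows that
\[
\E_{ij}\rho_{ij}\le\sqrt{2\log N/T}+2/T\le2\sqrt{\ell/T}.
\]
By \eqref{eq:bit}, a union bound over the $\ell$ bits and Jensen's inequality, the expected fraction of the weight that joins different clusters is at most $\ell(\ell/T)^{1/4}=1/500$. \qed

\subsection{Proof of Lemma~\ref{lem:capture}}

Since $0\le W^s\le W$ entrywise, $L_{W^s}\preceq L$. The first claim follows from Lemma~\ref{lem:cluster} and a union bound over the $\ell$ scales.

For the second claim we may assume $\|y\|_L>0$. Write $\Delta_e=|y_i-y_j|$ for an edge $e=\{i,j\}$, and let $\mathcal E_s=\{e:s/2<\Delta_e\le s\}$. An edge in none of these sets has $\Delta_e\le2^{1-\ell}\|y\|$. Such edges contribute at most $\frac12\|W\|_14^{1-\ell}\|y\|^2\le\frac12\|y\|_L^2$ to $\|y\|_L^2$.

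Fix a scale $s$. For an edge inside a cluster with weighted mean $c$, we have $\Delta_e^2\le2(y_i-c)^2+2(y_j-c)^2$. The weights of $C_s$ are the degrees of $W^s$, so
\[
\textstyle\sum_{e\text{ inside a cluster}}W^s_e\Delta_e^2\le2\|y\|_{C_s}^2 .
\]
Let $\beta_s$ be the $W^s$-weight of the edges between clusters. On $\mathcal E_s$ we have $\Delta_e\le s$ and $W^s_e\ge W_e\sin^4\frac12\ge W_e/20$. Hence $2\|y\|_{C_s}^2\ge\frac1{20}\sum_{e\in\mathcal E_s}W_e\Delta_e^2-s^2\beta_s$. Summing over the scales gives
\begin{equation}\label{eq:capture}
2\|y\|_{C(y)}^2\ge\tfrac1{40}\|y\|_L^2-\textstyle\sum_ss^2\beta_s .
\end{equation}
The scales are dyadic, so for every $\Delta\ge0$,
\[
\sum_ss^2\sin^4(\Delta/s)\le\sum_{s\le\Delta}s^2+\sum_{s>\Delta}\frac{\Delta^4}{s^2}\le3\Delta^2 .
\]
Lemma~\ref{lem:cluster} then gives $\E\sum_ss^2\beta_s\le\frac3{500}\|y\|_L^2$. By Markov's inequality, $\sum_ss^2\beta_s\le\frac1{80}\|y\|_L^2$ with probability at least $1/2$. Substituting into \eqref{eq:capture} proves the claim. \qed

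\subsection{Proof of Lemma~\ref{lem:progress}}

Let $X=H^{-1/2}LH^{-1/2}$, $\lambda=\lambda_{\max}(X)$ and $\Psi=\Psi(H)=\tr X^\ell$. The vector $g=H^{-1/2}\xi$ is standard Gaussian. With exact solves the algorithm would compute
\[
y=H^{-1/2}X^{\ell/2}g,\qquad\text{which has covariance }\Sigma=H^{-1/2}X^\ell H^{-1/2}.
\]

\paragraph{Three events.} The quantity $\|y\|_L^2=g^\top X^{\ell+1}g$ has mean
\[
\tr X^{\ell+1}\ge N^{-1/\ell}\Psi^{1+1/\ell}\ge\lambda\Psi/2\ge\bar\lambda\Psi/4 .
\]
Its second moment is at most three times the square of its mean. By the Paley-Zygmund inequality, with probability at least $1/12$,
\begin{equation}\label{eq:ev1}
\|y\|_L^2\ge\bar\lambda\Psi/8 .
\end{equation}
Except with probability $2N^2\e^{-\ell/2}\le1/100$, we have $\langle b,y\rangle^2\le\ell\,b^\top\Sigma b$ whenever $b$ is a coordinate vector or a difference of two coordinate vectors. On this event,
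\begin{equation}\label{eq:ev2}
\|y\|_M^2\le\ell\langle M,\Sigma\rangle\quad\text{for every $M$ that is a Laplacian plus a nonnegative diagonal matrix.}
\end{equation}
This includes matrices $M$ that depend on $y$. Finally, $\|g\|\le10\sqrt N$ except with probability $1/100$. By the choice of $\ell$, the solves of the step all succeed except with probability $10^{-3}$. So with probability at least $0.06$, the three events hold and the solves succeed. We condition on such an outcome.

\paragraph{Error of the solves.} Let $\vartheta=1/(2000\ell\sqrt{N\chi})$. The operator $H^{-1}L$ has norm $\lambda$ with respect to $\|\cdot\|_H$, and $\|H^{-1}\xi\|_H=\|g\|$. By induction, the error after $j+1$ solves is at most $((1+\vartheta)^{j+1}-1)\lambda^j\|g\|$ in this norm. Since $\lambda^\ell\le\Psi$,
\begin{equation}\label{eq:err}
\|\tilde y-y\|_H\le20\ell\vartheta\sqrt{N\Psi}=\tfrac1{100}\sqrt{\Psi/\chi}.
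\end{equation}

\paragraph{The new term has a large inner product with $\Sigma$.} From $L\preceq\bar\lambda H$, \eqref{eq:ev1} and \eqref{eq:err}, we get $\|\tilde y\|_L\ge\frac13\sqrt{\bar\lambda\Psi}$. From \eqref{eq:ev2} with $M=H$, the identity $\langle H,\Sigma\rangle=\Psi$ and \eqref{eq:err}, we get $\mu\|\tilde y\|^2\le\|\tilde y\|_H^2\le4\ell\Psi$. As $\bar\lambda\ge2$,
\[
\|\tilde y\|_L^2\ge\frac\mu{18\ell}\|\tilde y\|^2\ge4^{1-\ell}\|W\|_1\|\tilde y\|^2 .
\]
Thus both conclusions of Lemma~\ref{lem:capture} hold for $C=C(\tilde y)$ with conditional probability at least $0.49$. The overall probability is at least $0.06\cdot0.49>1/40$. In that case the step is not faulty, $C\preceq\chi\bar\lambda H$, and
\[
\|y\|_C\ge\|\tilde y\|_C-\sqrt{\chi\bar\lambda}\,\|\tilde y-y\|_H\ge\Big(\frac1{3\sqrt{160}}-\frac1{100}\Big)\sqrt{\bar\lambda\Psi}\ge\sqrt{\frac{\bar\lambda\Psi}{4000}} .
\]
Applying \eqref{eq:ev2} with $M=C$ gives $\langle C,\Sigma\rangle\ge\bar\lambda\Psi/(4000\ell)$.

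\paragraph{Decrease of the potential.} Let $Z=H^{-1/2}CH^{-1/2}/(\chi\bar\lambda)$ and $B=(I+Z)^{-1/2}$. Then $0\preceq Z\preceq I$ and $\Psi(H^+)=\tr((BXB)^\ell)$. For a unit vector $x$ we have $\|Bx\|\le1$, so Jensen's inequality gives $(x^\top BXBx)^\ell\le x^\top BX^\ell Bx$. Sum this over an orthonormal eigenbasis of $BXB$, and use $(I+Z)^{-1}\preceq I-Z/2$:
\[
\Psi(H^+)\le\tr\big(X^\ell(I+Z)^{-1}\big)\le\Psi-\tfrac12\tr(X^\ell Z)=\Psi-\frac{\langle C,\Sigma\rangle}{2\chi\bar\lambda}\le\Big(1-\frac1{8000\ell\chi}\Big)\Psi .
\]
This proves the lemma. \qed

\subsection{Proof of Theorem~\ref{thm:learn}}

There are $\ell\kappa=\Ocal(\ell^9)$ steps. Each uses $\Ocal(\ell^2T)=\Ocal(\ell^7)$ products and adds $\ell$ cluster Laplacians. The remaining cost follows from Lemma~\ref{lem:stars}.

A step is faulty with probability at most $\ell N^2(4/5)^\ell+\ell2^{-\ell}$. For large $c_0$, the probability that any step is faulty is therefore at most $\delta/2$. We analyze the modified process that leaves $H$ unchanged at a faulty step. It coincides with the algorithm when no step is faulty.

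In the modified process, each step adds a positive semidefinite matrix bounded by $L/\bar\lambda$. The values of $1/\bar\lambda$ sum to less than $1$, so $H\preceq\mu I+\kappa L$ at all times. Neither $\Psi(H)$ nor $\lambda=\lambda_{\max}(H^{-1}L)$ ever increases.

Initially $\lambda\le\|W\|_1/\mu\le2^\ell$. Suppose $\lambda\le\bar\lambda$ at the start of the phase with parameter $\bar\lambda$, so that $\Psi\le N\bar\lambda^\ell$. Call a step of this phase successful if it starts with $\lambda\le\bar\lambda/2$ or if it achieves the decrease in Lemma~\ref{lem:progress}. Given the past, each step is successful with probability at least $1/40$. By the Chernoff bound, at least $16000\ell^2\chi$ of the $\kappa$ steps are successful, except with probability $\e^{-\ell}$. If $\lambda>\bar\lambda/2$ still held after that many successes, we would have
\[
(\bar\lambda/2)^\ell<\Psi\le N\bar\lambda^\ell\e^{-2\ell}\le(\bar\lambda/2)^\ell,
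\]
which is impossible. So the phase ends with $\lambda\le\bar\lambda/2$. Except with probability $\ell\e^{-\ell}\le\delta/2$, the last phase ends with $\lambda\le1$, that is, with $L\preceq H$. \qed

\subsection{Proof of Corollary~\ref{coro:solve}}

Compute $H$ by Theorem~\ref{thm:learn} with failure probability $\delta/2$. Put $M=L+\Lambda$ and $K=H+\Lambda$. Since $\mu I\preceq\Lambda$, we have $M\preceq K\preceq\kappa M$. Starting from $x=0$, iterate $x\leftarrow x-K^{-1}(Mx-b)$, applying $K^{-1}$ by Lemma~\ref{lem:stars} to accuracy $1/(2\kappa)$.

Let $h=x-M^{-1}b$ be the current error. An exact step multiplies $\|h\|_M$ by at most $1-1/\kappa$. The inexact solve adds at most $\frac1{2\kappa}\|K^{-1}Mh\|_K\le\frac1{2\kappa}\|h\|_M$. Hence $\lceil2\kappa\log(1/\vartheta)\rceil$ iterations suffice, each with one product. The remaining failure probability $\delta/2$ is divided equally among them. \qed

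\subsection{Proof of Lemma~\ref{lem:box}}

Write $M_j=M+\Dcal(w^j)$. This matrix is positive definite with nonpositive off-diagonal entries, so its inverse is entrywise nonnegative. Also $M_j\1\ge w^j$. This gives the maximum principle
\begin{equation}\label{eq:max}
|b|\le w^j\text{ entrywise}\quad\Longrightarrow\quad\|M_j^{-1}b\|_\infty\le1 .
\end{equation}

Since $M_j\succeq\mu I$, accuracy $\vartheta$ implies $\|\tilde d^j-d^j\|_\infty\le\vartheta\|g\|/\mu\le\frac12$. So a coordinate that is halved has $|d^j_i|\le2$, and one that is not halved has $|d^j_i|>1$. By \eqref{eq:max}, $\|d^0\|_\infty\le1$. Moreover,
\[
M_{j+1}(d^{j+1}-d^j)=\Dcal(w^j-w^{j+1})d^j,
\]
and the right side is bounded entrywise in absolute value by $2w^{j+1}$. Hence $\|d^{j+1}-d^j\|_\infty\le2$, and $\|d\|_\infty\le2J+\frac32\le4J$.

Let $E_j=g^\top M_j^{-1}g=\|d^j\|_{M_j}^2$. This sequence is nondecreasing and $E_J=E$. From $\|d-d^J\|_{M_J}\le\frac14\sqrt E$ we obtain $-\langle g,d\rangle=(d^J)^\top M_Jd\ge\frac34E$ and $\|d\|_M^2\le\frac{25}{16}E\le2E$.

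The coordinates that are not halved in round $j$ have total weight at most $\sum_iw^j_i(d^j_i)^2\le E$. Thus $\|w^{j+1}\|_1\le\frac12\|w^j\|_1+\frac12E$, and so $\|w^J\|_1\le2^{-J}\|g\|_1+E$. For $\|h\|_\infty\le1$,
\[
-\langle g,h\rangle-\tfrac12\|h\|_M^2\le-\langle g,h\rangle-\tfrac12\|h\|_{M_J}^2+\tfrac12\|w^J\|_1\le\tfrac12E+\tfrac12\|w^J\|_1\le E+2^{-J-1}\|g\|_1 .
\]
This is the last claim. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose first that $R\ge D$ and that all solves succeed. For large $c_1$,
\[
J\ge1+\log(2+4RN/\gamma)\qquad\text{and}\qquad2^J\ge27R^2J^2/\gamma .
\]

\paragraph{The sublevel set.} We have $F(0)=1$ and $\varphi(z^\star)=1-\langle p,u^\star\rangle+\langle q,v^\star\rangle\ge1-2R$. Also $F(z^\star)\le\varphi(z^\star)+\gamma$. Suppose $F(z)\le1$. Then the regularizer is at most $2R$, which gives $\|z\|_\infty\le R(J-1)$. It follows that
\begin{equation}\label{eq:level}
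\|z-z^\star\|_\infty\le RJ,\qquad\|A(z)\|_1\le1+2\|z\|_\infty\le2RJ,\qquad\|\nabla F(z)\|_1\le4RJ+5\le9RJ .
\end{equation}

\paragraph{One iteration.} Let $F(z)\le1$, $g=\nabla F(z)$ and $M=\nabla^2F(z)$. Up to an affine function, $F$ is a positive combination of exponentials of linear forms. Each form changes by at most $1$ along a step $h$ with $\|h\|_\infty\le\frac12$. For such steps, \eqref{eq:exp} gives
\begin{equation}\label{eq:model}
\tfrac13\|h\|_M^2\le F(z+h)-F(z)-\langle g,h\rangle\le\|h\|_M^2 .
\end{equation}
The upper bound and Lemma~\ref{lem:box} show that the next iterate satisfies
\[
F(z^+)\le F(z)-\frac{3E}{32J}+\frac{2E}{64J^2}\le F(z)-\frac E{16J}.
\]
In particular, $F$ never increases and \eqref{eq:level} holds throughout.

Now suppose $\Delta=F(z)-F(z^\star)\ge\gamma$, and put $h_0=(z^\star-z)/(2RJ)$. Convexity and the lower bound in \eqref{eq:model} give
\[
-\langle g,h_0\rangle-\tfrac13\|h_0\|_M^2\ge F(z)-F(z+h_0)\ge\frac\Delta{2RJ}.
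\]
Using $h=\frac23h_0$ in Lemma~\ref{lem:box}, we obtain
\[
E\ge\frac\Delta{3RJ}-2^{-J-1}\cdot9RJ\ge\frac\Delta{6RJ}.
\]
So $\Delta$ is multiplied by at most $1-1/(96RJ^2)$ as long as it is at least $\gamma$. Initially $\Delta\le2R\le\gamma\e^J$. The final iterate therefore has $\Delta\le\gamma$. This also holds if the algorithm stops at a minimizer of $F$. In both cases $\varphi(z)-\varphi(z^\star)\le2\gamma=(\varepsilon/5)^2$.

\paragraph{The margins.} Let $r=A(z)\1$. Minimizing $\varphi$ over $u$ lowers it by
\[
\textstyle\sum_i\big(r_i-p_i+p_i\log(p_i/r_i)\big)\ge\|\sqrt r-\sqrt p\|^2,
\]
where we used $\log t\le t-1$ at $t=\sqrt{r_i/p_i}$. Thus $\|\sqrt r-\sqrt p\|\le\varepsilon/5$, and
\[
\|r-p\|_1\le\|\sqrt r-\sqrt p\|\,\|\sqrt r+\sqrt p\|\le\tfrac\varepsilon5\big(2+\tfrac\varepsilon5\big)\le\tfrac\varepsilon2 .
\]
The same argument applies to the columns, so $\|\nabla\varphi(z)\|_1\le\varepsilon$.

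\paragraph{Cost.} A run makes $\Ocal(RJ^4)$ calls to Corollary~\ref{coro:solve}, among which we divide the failure probability $\delta$. By \eqref{eq:level}, both $\|W\|_1/\mu$ and the inverse of the required accuracy are polynomial in $NR/\varepsilon$. A run therefore costs $R\log^{\Ocal(1)}(NR/(\varepsilon\delta))$ products and $NR\log^{\Ocal(1)}(NR/(\varepsilon\delta))$ other operations.

If $D$ is unknown, try $R=1,2,4,\dots$. Abandon a run that exceeds this budget, and test each output with two products. With probability at least $1-\delta$, the process stops no later than the first guess $R\ge D$, which is less than $2D$. Summing the budgets proves the theorem. \qed

\subsection{Proof of Corollary~\ref{coro:pos}}

Any exact scaling satisfies $\e^{u_i}=p_i/(A\e^{-v})_i$. The numerators differ by a factor of at most $1/s$, and the denominators by a factor of at most $\omega$. So the entries of $u$ span an interval of length at most $\log(\omega/s)$, and the same holds for $v$. The two intervals intersect, because $\sum_{i,j}a_{ij}\e^{u_i-v_j}=1=\sum_{i,j}a_{ij}$. Subtracting a common point from $u$ and $v$ gives a scaling of norm at most $\log(\omega/s)$. Now apply Theorem~\ref{thm:main}. \qed

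\section{Proofs of results in Section~\ref{sec:det}}

\subsection{Proof of Theorem~\ref{thm:acc}}

Let $\mathcal B=[-2R,2R]^m$, and let $u_\lambda$ be the minimizer of $f$ over $\R^m$.

\paragraph{The minimizer lies in $\mathcal B$.} Put $h=u_\lambda-u^\star$, and let $i$ be a coordinate at which $h$ is largest. Then
\[
r_i(u_\lambda)=\sum_jq_j\frac{a^\star_{ij}\e^{h_i}}{\sum_{i'}a^\star_{i'j}\e^{h_{i'}}}\ge\sum_ja^\star_{ij}=p_i .
\]
The optimality condition $r_i-p_i+\lambda p_i(u_\lambda)_i=0$ gives $(u_\lambda)_i\le0$, so $h_i\le R$. In the same way, the smallest coordinate of $h$ is at least $-R$. Hence $u_\lambda\in\mathcal B$.

\paragraph{The steps are short.} Denote the new iterates by $u^+,w^+$, and let $d=\tau(w^+-\bar w)$. The definitions of $y$ and $\bar w$ give
\begin{equation}\label{eq:couple}
y+d=(1-\tau)u+\tau w^+ .
\end{equation}
We claim that the $\ell_\infty$-distance from $u$ to $\mathcal B$ is always at most $1/\tau$. Assume this at the current iteration. Since $w\in\mathcal B$, we have $\|y\|_\infty\le2R+1/\tau$ and $\|\bar w\|_\infty\le2R+1$. Using $\tau\le1/(50R)$,
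\begin{equation}\label{eq:short}
\|d\|_\infty\le\tau(4R+1)\le\tfrac1{10},\qquad\lambda\|y\|_\infty\le1 .
\end{equation}
By \eqref{eq:couple}, $y+d$ is within $1/\tau-1$ of $\mathcal B$. Also $\|u^+-(y+d)\|_\infty\le\frac3{10}$. This proves the claim by induction.

\paragraph{Descent.} For any $y$ and any $h$ with $\|h\|_\infty\le1$, the inequality $\log t\le t-1$ gives $\zeta(y+h)-\zeta(y)\le\sum_ir_i(y)(\e^{h_i}-1)-\langle p,h\rangle$. With \eqref{eq:exp} and $g=\nabla f(y)$,
\begin{equation}\label{eq:sep}
f(y+h)\le f(y)+\textstyle\sum_i\big[g_ih_i+(r_i(y)+\tfrac\lambda2p_i)h_i^2\big].
\end{equation}
Apply this to $h=u^+-y$. If $r_i\le4p_i$, then $h_i=d_i$ and the $i$-th term is at most $g_id_i+5p_id_i^2$. If $r_i>4p_i$, then \eqref{eq:short} gives $g_i\ge r_i-2p_i\ge r_i/2$, and so $r_i+\frac\lambda2p_i\le\frac94g_i$. The $i$-th term is then at most $-\frac15g_i+\frac9{100}g_i\le-\frac1{10}g_i\le g_id_i$. Since $5\tau^2=\lambda/2$,
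\begin{equation}\label{eq:descent}
f(u^+)\le f(y)+\langle g,d\rangle+\tfrac\lambda2\|w^+-\bar w\|_P^2 .
\end{equation}

\paragraph{Contraction.} By \eqref{eq:couple}, \eqref{eq:descent} and convexity,
\[
f(u^+)\le(1-\tau)f(u)+\tau\big[f(y)+\langle g,w^+-y\rangle\big]+\tfrac\lambda2\|w^+-\bar w\|_P^2 .
\]
The point $w^+$ minimizes $\tau\langle g,\cdot\rangle+\frac\lambda2\|\cdot-\bar w\|_P^2$ over $\mathcal B$, and $u_\lambda\in\mathcal B$. Hence
\[
\tau\langle g,w^+\rangle+\tfrac\lambda2\|w^+-\bar w\|_P^2+\tfrac\lambda2\|u_\lambda-w^+\|_P^2\le\tau\langle g,u_\lambda\rangle+\tfrac\lambda2\|u_\lambda-\bar w\|_P^2 .
\]
Moreover, $\|u_\lambda-\bar w\|_P^2\le(1-\tau)\|u_\lambda-w\|_P^2+\tau\|u_\lambda-y\|_P^2$. Strong convexity gives $f(y)+\langle g,u_\lambda-y\rangle+\frac\lambda2\|u_\lambda-y\|_P^2\le f(u_\lambda)$. Combining these four inequalities shows that
\[
f(u)-f(u_\lambda)+\tfrac\lambda2\|u_\lambda-w\|_P^2
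\]
is multiplied by at most $1-\tau$ in each iteration. Its initial value is $\zeta(0)-\zeta(u_\lambda)\le\|\nabla\zeta(0)\|_1\|u_\lambda\|_\infty\le4R$. After the stated number of iterations, $f(u)-f(u_\lambda)\le\varepsilon^2/32$.

\paragraph{The gradient.} Apply \eqref{eq:sep} at $u$ with $h=-\frac\varepsilon8\sign\nabla f(u)$. Since $\|r(u)\|_1=1$, we get $\frac\varepsilon8\|\nabla f(u)\|_1\le\frac{\varepsilon^2}{32}+2(\frac\varepsilon8)^2$, that is, $\|\nabla f(u)\|_1\le\varepsilon/2$. Strong convexity gives $\lambda\|u-u_\lambda\|_P\le\sqrt\lambda\,\varepsilon/4\le\varepsilon/4$. Finally, $\lambda\le\varepsilon/(250R)$, so
\[
\|\nabla\zeta(u)\|_1\le\|\nabla f(u)\|_1+\lambda\|u\|_P\le\tfrac\varepsilon2+\tfrac\varepsilon4+2\lambda R\le\varepsilon .
\]
This proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

In this proof, set $\tau=4\varepsilon$ and $w=n/k$. The hypotheses give
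\begin{equation}\label{eq:par}
k\tau\le\tfrac1{32},\qquad16k^2\tau\le R/2,\qquad k^2/n\le\tau/8,\qquad w\ge2k^2 .
\end{equation}

\paragraph{The instances.} Let $B=I-\frac14L_{\mathrm{path}}$, where $L_{\mathrm{path}}$ is the Laplacian of the unweighted path on $k$ vertices. Thus $B$ is symmetric, tridiagonal and stochastic, with $B_{ab}\ge\frac14$ for $|a-b|\le1$. We will choose a nonnegative $n\times k$ matrix $M$ with row sums $1$ and column sums $w$. Denote its columns by $m_1,\dots,m_k$, and let $m_1$ be the indicator of the first $w$ coordinates. Set
\[
A=\frac{MBM^\top}{wn},\qquad p=\frac{1-\tau}n\1+\frac\tau wm_1,\qquad q=\frac1n\1 .
\]
The matrix $A$ is symmetric and all its margins equal $1/n$. We also have $\frac1{2n}\le p_i\le\frac2n$.

\paragraph{The resisting oracle.} Write $\rho_t=\1-\sum_{a\le t}m_a$. When the $t$-th query $x_t$ arrives, the columns $m_1,\dots,m_t$ have been fixed. Choose $m_{t+1}$ to be a vertex of the polytope
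\[
\Big\{h\in\R^n:\ 0\le h\le\rho_t,\quad\langle h,x\rangle=\frac{\langle\rho_t,x\rangle}{k-t}\ \text{ for }x\in\{\1,x_1,\dots,x_t\}\Big\}.
\]
The polytope is nonempty, since it contains $\rho_t/(k-t)$. By induction, every column has sum $w$, and
\begin{equation}\label{eq:flat}
\langle m_a,x_t\rangle=\frac{\langle\rho_t,x_t\rangle}{k-t}\qquad\text{for all }a>t .
\end{equation}
So $M^\top x_t$ is already determined, and its entries with index at least $t+1$ are equal. The entries of $BM^\top x_t$ with index at least $t+2$ have this same value. Hence $Ax_t$ is a known linear combination of $m_1,\dots,m_{t+1}$ and $\rho_{t+1}$. The oracle returns this vector, which is exact for every later choice of the columns.

Suppose the algorithm returns $(u,v)$ after $K\le k/2-3$ products. Treat $x=\e^u$ and $y=\e^{-v}$ as queries $K+1$ and $K+2$, and continue with zero queries up to $t=k-1$. At the last step the polytope is $\{\rho_{k-1}\}$, so the rows of $M$ sum to $1$. The algorithm is deterministic, so it returns $(u,v)$ on the resulting matrix $A$.

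At step $t$ there are at most $k$ equality constraints. A vertex therefore has at most $k$ coordinates strictly between their bounds. Call $i$ \emph{pure} if the $i$-th row of $M$ is a coordinate vector. An index that is never strictly between its bounds is pure, so at most $k^2$ indices are not pure. Let $S_a=\{i:M_{ia}=1\}$. Then $|S_a|\ge w-k^2\ge w/2$, and $S_1$ is the support of $m_1$.

\paragraph{The output is not accurate.} Let $\rho=\rho_{K+3}$, so that $\|\rho\|_1=w(k-K-3)\ge n/2$. By \eqref{eq:flat}, there are numbers $\bar x,\bar y>0$ such that, for all $a>K+3$,
\[
(M^\top x)_a=(BM^\top x)_a=w\bar x,\qquad(M^\top y)_a=(BM^\top y)_a=w\bar y .
\]
In particular, $\bar x\langle\rho,y\rangle=\bar y\langle\rho,x\rangle$. By nonnegativity, $(Ay)_i\ge\rho_i\bar y/n$ for every $i$. If $\rho_i=1$, then $(Ax)_i=\bar x/n$. Let $\mathcal F=\{i:\rho_i=1\}$ and $\mathcal G=\{i:\rho_i>0\}$. Then
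\[
\sum_{j\in\mathcal F}y_j(Ax)_j\le\frac{\bar x\langle\rho,y\rangle}n=\frac{\bar y\langle\rho,x\rangle}n\le\sum_{i\in\mathcal G}x_i(Ay)_i .
\]
The left side is the mass of the columns in $\mathcal F$ after scaling, and the right side is the mass of the rows in $\mathcal G$. The set $\mathcal G$ is disjoint from $S_1$. Also $|\mathcal G|\ge n/2$ and $|\mathcal G\setminus\mathcal F|\le k^2$. Hence
\[
\|\nabla\varphi(u,v)\|_1\ge\sum_{j\in\mathcal F}q_j-\sum_{i\in\mathcal G}p_i=\frac{\tau|\mathcal G|-|\mathcal G\setminus\mathcal F|}n\ge\frac\tau2-\frac\tau8>\varepsilon .
\]

\paragraph{The instance is scalable.} A nonnegative matrix can be scaled to given positive margins if some nonnegative matrix with the same support has those margins \cite{menon,idel}. For $|a-b|\le1$, the matrix $A$ is constant on $S_a\times S_b$, with total mass at least $1/(16k)$ there.

Start from $(1-\tau)A$. For each column $j$, choose $a$ with $M_{ja}>0$ and add mass $\tau/n$ uniformly on $S_a\times\{j\}$. Then, for $b=a,a-1,\dots,2$, remove mass $\tau/n$ uniformly from $S_b\times S_b$ and add it uniformly on $S_{b-1}\times S_b$. The net effect is to add $\tau/n$ to column $j$ and to spread $\tau/n$ over the rows in $S_1$. The resulting matrix has margins $p,q$. Mass is added only on the support of $A$. Each block $S_b\times S_b$ loses at most $\tau<(1-\tau)/(16k)$. So the support is unchanged, and \ref{A1} holds.

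\paragraph{The bound on $D$.} Now let $(u,v)$ be an exact scaling. For $\theta\in\R$, put $U=\{i:u_i>\theta\}$ and $V=\{j:v_j>\theta\}$. The matrix $A^\star-A$ is nonnegative on $U\times V^c$ and nonpositive on $U^c\times V$. Subtracting its total over the columns in $V$ from its total over the rows in $U$ gives
\begin{equation}\label{eq:cut}
\sum_{(i,j)\in(U\times V^c)\cup(U^c\times V)}a_{ij}\,|\e^{u_i-v_j}-1|=\sum_{i\in U}\big(p_i-\tfrac1n\big)\le\tau .
\end{equation}
The rows in $S_a$ are identical and have equal targets, so $u$ takes a single value $u_{(a)}$ on $S_a$. Likewise $v$ takes a single value $v_{(a)}$ on $S_a$. If $|a-b|\le1$ and $u_{(a)}\ne v_{(b)}$, apply \eqref{eq:cut} with $\theta$ between these two values. This gives $|\e^{u_{(a)}-v_{(b)}}-1|\le16k\tau\le\frac12$, and hence $|u_{(a)}-v_{(b)}|\le32k\tau$.

Any two of the values $u_{(a)},v_{(b)}$ are linked by at most $k$ such pairs. After a common shift, they all lie in $[-\beta,\beta]$ with $\beta=16k^2\tau$. Every row of $A$ has mass at least $1/(2n)$ on the pure columns, and every column has the same on the pure rows. The margin equations therefore give
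\[
u_i\le\beta+\log4,\qquad v_j\ge-\beta-\log2\qquad\text{for all }i,j .
\]
Substituting these bounds back into the margin equations gives $u_i\ge-\beta-\log4$ and $v_j\le\beta+\log4$. By \eqref{eq:par}, $D\le R/2+2\le R$.

\paragraph{The bound on $\sigma_2$.} The gap has the variational form
\[
\sigma_2=\min_{f\text{ nonconstant}}\frac{\min_g\sum_{i,j}a^\star_{ij}(f_i-g_j)^2}{\min_c\sum_ip_i(f_i-c)^2}.
\]
Since $a^\star_{ij}\ge\e^{-2R}a_{ij}$ and $p_i\le2/n$, it is at least $\frac12\e^{-2R}$ times the corresponding quantity for $A$ with uniform margins. That quantity is $1-s_2^2$, where $s_2$ is the second largest singular value of $nA=MBM^\top/w$.

The matrix $B$ is positive semidefinite, with second largest eigenvalue $1-\sin^2\frac\pi{2k}\le1-1/k^2$. The operator norm of $M$ is at most $\sqrt w$, and $M^\top$ maps $\1^\perp$ into $\1^\perp$. Hence $s_2\le1-1/k^2$, and $\sigma_2\ge\e^{-2R}/(2k^2)$. \qed

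\end{document}
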